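\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\Lr}{\mathrm{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
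\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[From characters to isomorphisms]{Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: from characters to isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For all positive integers $M,N$, we prove that the homology of the positive part of the homogeneous affine Springer fiber for $\GL_N$ of slope $M/N$ is isomorphic, as a bigraded module, to the Hodge associated graded of a sum of minimally supported Cherednik algebra modules. Boixeda Alvarez, Hameister and Ma showed that the two have the same character. We also prove torus-equivariant and quantized versions, and we recover their coherent sheaf on the Hilbert scheme from affine Springer fibers. No shuffle theorem is used, so the shuffle theorem of Kim and Oh becomes a consequence.
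\end{abstract}
\maketitle

\section{Introduction}

Let $M=dm$ and $N=dn$ be positive integers with $\gcd(m,n)=1$. Set $c=m/n$ and $\delta=(MN-M-N+d)/2$. Boixeda Alvarez, Hameister and Ma \cite{BHM} study three objects depending on $(M,N)$:
\begin{enumerate}
\item the homology of the positive part $\Fl_\gamma^+$ of a regular semisimple homogeneous affine Springer fiber for $\GL_N$ of slope $c$;
\item a sum $\Lr_{M,N}$ of minimally supported modules over the rational Cherednik algebra, with its Hodge filtration;
\item a coherent sheaf $\mathcal F_{M,N}$ on the Hilbert scheme of $N$ points.
\end{enumerate}
Their main theorem \cite[Theorem 9.7]{BHM} says that these give the same bigraded $S_N\times S_d$-character, which determines the Poincar\'e series of the homology of the $(M,N)$ torus link. The characters are computed separately and are then matched by the shuffle theorem of Kim and Oh \cite{KO}, so the proof gives no map from (1) to (2) or (3). In this paper we construct such maps and prove that they are isomorphisms.

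Module-level results were known in special cases. For $d=1$, Varagnolo and Vasserot \cite{VV} and Oblomkov and Yun \cite{OY1} realized the simple module in affine Springer homology, without reference to the Hodge filtration. For its spherical part, \cite{OY2} describes the geometric filtrations algebraically. For $M=N+1$, Carlsson and Oblomkov \cite{CO} identified the homology with the diagonal coinvariants. For integral slopes, Boixeda Alvarez and Losev \cite{BL} related the completed equivariant homology to the Procesi bundle. From \cite{BL} we borrow the idea of comparing bimodules.

\subsection{Affine Springer fibers and minimal support representations}
Let $\Hr$ be the rational Cherednik algebra of $S_N$ acting on $\CC^N$, at parameter $c$, and put
\[
\Lr=\bigoplus_{\tau\vdash d}V_\tau\otimes \Lr_c(n\tau).
\]
Here $V_\tau$ is a simple $S_d$-module and $\Lr_c(n\tau)$ is the simple $\Hr$-module of lowest weight $n\tau$. Thus $\Lr$ is $\Lr_{M,N}\otimes\CC[x_1+\dots+x_N]$ twisted by the sign of $S_d$. It carries the Hodge filtration $F$ of \cite[\S8.1]{BHM}, which starts in degree $0$. Let $\gr_{i,j}\Lr$ be the subspace of $\gr^F_j\Lr$ on which $\eu=\frac12\sum(x_ky_k+y_kx_k)$ acts by $i-j+d/2$. Let $\Fl^+_{\gamma,i}$ be the part of $\Fl_\gamma^+$ of area $i$.

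\begin{thm}[see Theorem \ref{thm:positive}]\label{thm:A}
For all $M,N$ there is an $S_d$-equivariant isomorphism of bigraded $\CC[x_1,\dots,x_N,y_1,\dots,y_N]\rtimes S_N$-modules
\[
\bigoplus_{i,j}H^{BM}_{2\delta-2j}(\Fl^+_{\gamma,i})\;\cong\;\bigoplus_{i,j}\gr_{i,j}\Lr .
\]
On the left, $S_N$ and the $x_k$ act by the affine Springer action, $ny_k$ acts by the Chern class of the $k$-th tautological line bundle, and $S_d$ acts by monodromy.
\end{thm}

Taking characters recovers the comparison of (1) and (2) in \cite{BHM}. Our only combinatorial input is that area and dinv have the same one-variable distribution on coprime parking functions \cite{GMV,MTW}. The characters of the two sides are computed in \cite[Theorems 1.3 and 1.4]{BHM}. Together with those computations, Theorem \ref{thm:A} therefore gives a new proof of the shuffle theorem of \cite{KO}, and for $d=1$ of the rational shuffle theorem \cite{Mel}.

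\subsection{Equivariant homology and quantization}
The torus $T=(\CC^*)^d$ in the centralizer of $\gamma$ acts on the whole affine Springer fiber $\Fl_\gamma$, and so does a torus $\CC^*$ coming from homogeneity. Their algebraic counterpart is a filtered $\Hr\otimes\Dc(\CC^d)$-module $\Lb$. It comes from a Hodge module on $\mathfrak{gl}_M\times\CC^d$ which is suggested in the last remark of \cite{BHM}, and which for $m=1$ is the Harish-Chandra module of \cite{Gin}.

\begin{thm}[see Theorems \ref{thm:quantum} and \ref{thm:positive}]
There are isomorphisms of graded modules
\[
H_*^{T\times\CC^*}(\Fl_\gamma)\cong\mathrm{Rees}\,\Lb[x^{-1}],\qquad
H_*^{\CC^*}(\Fl_\gamma)\cong\mathrm{Rees}\,\Lr[x^{-1}],\qquad
H_*^{T}(\Fl^+_\gamma)\cong\gr\Lb .
\]
In particular, the Hodge filtration is the filtration by homological degree.
\end{thm}

\subsection{Sheaves on the Hilbert scheme}
Let $A\subset\CC[x,y]$ be the space of alternating polynomials and $A^0=\CC[x,y]^{S_N}$, so that $\Hilb^N(\CC^2)=\operatorname{Proj}\bigoplus_kA^k$ \cite{Hai}. Let $\pr$ be the projection from the affine flag variety to the affine Grassmannian, and $\Sp_\gamma^+=\pr(\Fl_\gamma^+)$. Since $\pr^{-1}(\Sp_\gamma^+)\subset\Fl^+_{t\gamma}$, each $a\in A$ defines a map
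\begin{equation}\label{eq:star}
H_*(\Sp^+_\gamma)\to H_*(\Sp^+_{t\gamma}),\qquad v\mapsto\pr_*(a\cdot\pr^*v).
\end{equation}

\begin{thm}[see Theorem \ref{thm:sheaf}]
The maps \eqref{eq:star} make $\bigoplus_{k\ge0}H_*(\Sp^+_{t^k\gamma})$ a graded $\bigoplus A^k$-module. The associated sheaf on $\Hilb^N(\CC^2)$ is $\mathcal F_{M,N}\boxtimes\Oc_{\CC\times0}$, where the second factor records the center of mass.
\end{thm}

\begin{rem}
The idea of assembling these homology groups into a sheaf is due to Gorsky, Kivinen and Oblomkov \cite{GKO}, who identify their sheaf for the slopes $k$ and $k+1/N$. A statement of the above kind is anticipated in \cite[Remark 1.5]{BHM}. The action in \cite{GKO} is defined by convolution. We work with \eqref{eq:star} and do not compare the two definitions.
\end{rem}

\subsection{Organization of the paper}
We embed both sides in one space of operators, introduced in \S\ref{sec:periods}. On the constructible side (\S\ref{sec:ASF}) the embedding comes from restriction to the regular locus of the affine Springer fiber. On the coherent side (\S\ref{sec:hodge}) it comes from integration over companion matrices. In \S\ref{sec:comparison} we obtain inclusions between the images, and two rank counts show that they are equalities. Hilbert schemes are treated in \S\ref{sec:hilb}.

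\section{Bimodules and periods}\label{sec:periods}

The algebra $\Hr$ is generated by $\CC[x]\rtimes S_N$ and $\CC[y]\rtimes S_N$, with $[y_i,x_j]=cs_{ij}$ for $i\ne j$ and $[y_i,x_i]=1-c\sum_{j\ne i}s_{ij}$. Let $\Dc=\Dc(\CC^d)$, with coordinates $\xi_a$, derivatives $\partial_a$ and symbols $\eta_a$. Put $\Hr'=\Hr[x^{-1}]$, $\Dc'=\Dc[\xi^{-1}]$ and $z_a=-\xi_a\partial_a$. A \emph{bimodule} is a left $\Hr'\otimes\Dc'$-module.

Let $\xi^{(n)}$ be the $N$-tuple in which each $\xi_a$ is repeated $n$ times. Let $\fa$ be the kernel of the substitution $x=\xi^{(n)}$ on $\CC[x]^{S_N}\otimes\CC[\xi]$, or on its Laurent version. Writing $p_k$ for power sums, put
\[
E_k=\frac{p_k(x)-np_k(\xi)}k\quad(k\ge1),\qquad E_0=\frac{x_1\cdots x_N}{(\xi_1\cdots\xi_d)^n}-1,\qquad \Eu=\eu+\sum_a\xi_a\partial_a+\frac d2 .
\]
The $E_k$ with $k\geq1$ generate $\fa$, the element $E_0$ lies in its Laurent version, and $[\Eu,E_k]=kE_k$.

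\begin{defn}
A \emph{period} on a bimodule $\mathbb B$ is a $\Dc'$-linear map $\ell\colon\mathbb B\to\CC[\xi^{\pm1}]$ such that $\ell(wv)=\ell(v)$ for $w\in S_N$ and $\ell(y_iv)=0$ for all $i$.
\end{defn}

By the PBW theorem, the right $\Hr'$-module $\Hr'/(\sum y_i\Hr'+\sum(w-1)\Hr')$ is $\CC[x^{\pm1}]$. It is the Dunkl representation twisted by the anti-involution $(x,y,w)\mapsto(x,-y,w^{-1})$. Hence $\mathbb E=\Hom_\CC(\CC[x^{\pm1}],\CC[\xi^{\pm1}])$ is a bimodule, and a period defines a bimodule map
\[
\Phi\colon\mathbb B\to\mathbb E,\qquad \Phi(v)(f)=\ell(fv).
\]

\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item A bimodule that is finitely generated over $\Hr'$ and is torsion over $\CC[z]$ or over $\CC[\xi]$ is zero. The same holds with $\Hr,\Dc$ in place of $\Hr',\Dc'$.
\item Two nonzero sub-bimodules of $\mathbb E$ on which $\fa$ acts locally nilpotently have nonzero intersection.
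\end{enumerate}
\end{lem}
\begin{proof}
(1) A single nonzero polynomial kills all the generators. It commutes with $\Hr'$, so it kills the module. The algebras $\Dc'$ and $\Dc$ are simple.

(2) Let $\mathfrak p\subset\CC[x^{\pm1},\xi^{\pm1}]$ be an associated prime of such a sub-bimodule. It contains $\fa$, and it meets $\CC[\xi^{\pm1}]$ trivially because $\mathbb E$ is torsion-free over that ring. So $\mathfrak p$ is the ideal of a graph $x=w\xi^{(n)}$, and by applying $w^{-1}$ we may take $w=1$. An element of $\mathbb E$ killed by $\mathfrak p$ has the form $f\mapsto g(\xi)f(\xi^{(n)})$. Any two nonzero elements of this form have a common nonzero multiple.
\end{proof}

Both rank counts will produce the series
\[
\Pi(h)=\frac{N!}{n!^d}\left(\frac{P(h)}{1-h}\right)^d,\qquad P(h)=\sum_{\mathsf p}h^{(m-1)(n-1)/2-\sum_i\mathsf p_i}.
\]
Here $\mathsf p$ runs over the $(m,n)$-parking functions: the words in $\{0,\dots,m-1\}^n$ with $\#\{i:\mathsf p_i<k\}\ge kn/m$ for $1\le k\le m$.

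\part{Constructible side}

\section{Equivariant homology of affine Springer fibers}\label{sec:ASF}

\subsection{Fixed points and cells}
Let $\wt K=\prod_{a=1}^d\CC(\!(\varpi_a)\!)$ and $\wt\Oc=\prod_a\CC[\![\varpi_a]\!]$. Put $t=(\varpi_a^n)_a$ and $\gamma=(\zeta_a\varpi_a^m)_a$, where the $\zeta_a^n$ are distinct and nonzero. The ring $R=\CC[\![t,\gamma]\!]$ has codimension $\delta$ in $\wt\Oc$. The ind-variety $\Sp_\gamma$ parametrizes $\gamma$-stable $\CC[\![t]\!]$-lattices in $\wt K$. The ind-variety $\Fl_\gamma$ parametrizes decreasing chains $(\Lambda_i)_{i\in\Z}$ of such lattices with $\Lambda_{i+N}=t\Lambda_i$ and with each $\mathcal L_i=\Lambda_{i-1}/\Lambda_i$ a line. Thus $\pr(\Lambda_\bullet)=\Lambda_0$. Both spaces have dimension $\delta$, and the group $\Z^d$ generated by the $\varpi_a$ acts freely on them with compact quotient \cite{KL,Bez}.

The \emph{length} of a chain is the relative dimension $[\wt\Oc:\Lambda_0]$. It is locally constant, and $\Fl_{\gamma,i}$ denotes the locus of length $i$. A superscript $+$ imposes $\Lambda_0\subset\wt\Oc$. After passing to dual lattices, these are the area and the positive part of \cite[\S5]{BHM}.

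Let $\wt T=T\times\CC^*$ act on $\varpi_a^k$ with weight $z_a+k\hbar$, and give this weight the label $a+kd\in\Z$. A fixed point is determined by the sequence $\nu=(\nu_i)$ of weights of the $\mathcal L_i$. The label sequences $\bar\nu$ that occur are the bijections $\Z\to\Z$ with $\bar\nu_{i+N}=\bar\nu_i+N$ in which $k+M$ always appears after $k$. Write $|\nu|$ for the length. By \cite{GKM} (see also \cite[\S5]{BHM}), the Iwahori orbits pave $\Fl_\gamma$ by $\wt T$-stable affine spaces $C_\nu$, with
\begin{equation}\label{eq:dim}
\dim C_\nu=\#\{(i,j):1\le i\le N,\ j<i,\ 0<\bar\nu_j-\bar\nu_i<M\}.
\end{equation}

Homology will mean the direct limit of the Borel--Moore homology of projective subvarieties, with complex coefficients. By the paving, $H_*^{\wt T}(\Fl_\gamma)$ is free over $\CC[z,\hbar]$, part of a basis spans $H_*^{\wt T}(\Fl^+_\gamma)$, and homology for a subtorus is obtained by specialization. Let $\Hb\supset\Hb^+$ be the specializations of these two modules at $\hbar=1$. Let $F_j\Hb$ be the image of $H^{\wt T}_{2\delta-2j}(\Fl_\gamma)$. Then $F_{-1}\Hb=0$, the Rees module of $\Hb$ is $H_*^{\wt T}(\Fl_\gamma)$, and $\gr\Hb=H_*^T(\Fl_\gamma)$. The classes $[\nu]$ form a basis of $\Hb\otimes_{\CC[z]}\CC(z)$.

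\begin{thm}[\cite{GMV,MTW}]\label{thm:MTW}
Let $d=1$, and let $\nu$ run over the fixed points with $\Lambda_0\subset\wt\Oc$ and $\Lambda_0\not\subset\varpi\wt\Oc$. Then $\sum_\nu h^{|\nu|}=\sum_\nu h^{\delta-\dim C_\nu}=P(h)$.
\end{thm}
Indeed, the $\bar\nu^{-1}$ are, up to translation, the $m$-stable affine permutations of \cite{GMV}. The two identities follow from the bijectivity of the Anderson map \cite{GMV} and of the Pak--Stanley map \cite{MTW}.

\subsection{The bimodule structure}
We recall the action of \cite{VV,OY1}. Let $u_i$ be the cap product with $c_1(\mathcal L_i)$, and let $\pi$ be induced by $(\Lambda_i)\mapsto(\Lambda_{i+1})$. Let $\iota$ be the inclusion of the zero locus of $\gamma\colon\mathcal L_i\to\mathcal L_{i+1}$. On this locus, forgetting $\Lambda_i$ is a $\mathbb P^1$-bundle $\rho$, and the Springer reflection is $s_i=1+\iota_*\rho^*\rho_*\iota^!$. In the fixed point basis,
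\begin{equation}\label{eq:action}
u_i[\nu]=\nu_i[\nu],\qquad \pi[\nu]=[(\nu_{i+1})_i],\qquad
s_i[\nu]=[\nu]+\frac{\nu_{i+1}-\nu_i-m\hbar}{\nu_{i+1}-\nu_i}\bigl([s_i\nu]-[\nu]\bigr).
\end{equation}
The fraction vanishes exactly when $s_i\nu$ does not lie in $\Fl_\gamma$. At $\hbar=1$ these operators represent the trigonometric Cherednik algebra. This algebra is $\Hr'$ \cite{Suz}, by
\[
u_i=n\,y_ix_i+m\sum_{j<i}s_{ij},\qquad \pi=s_{N-1}\cdots s_1x_1 .
\]

Let $\xi_a$ be induced by multiplication by $\varpi_a$ on the $a$-th factor of $\wt K$. It substitutes $z_a+\hbar$ for $z_a$, both in $\nu$ and in scalars, and it commutes with \eqref{eq:action}. So $\Hb$ is a filtered bimodule, with $z_a=-\xi_a\partial_a$. Since $\sum_{i=1}^N u_i=n(\eu+N/2)$ and $\sum_{i=1}^N\nu_i=n\sum z_a+d\binom n2+n|\nu|$ at $\hbar=1$, \emph{the operator $\Eu$ acts on $\Hb$ by the length.}

As $(\zeta_a)$ varies, the equivariant homology forms a local system, by the relative paving in \cite[\S5.2]{BHM}. It embeds in the constant system spanned by the fixed points, so it is constant. Permuting the factors of $\wt K$ therefore gives an action of $S_d$ on $(\Hb,F,\Hb^+)$ which commutes with $\Hr'$ and permutes the $\xi_a$ and the $z_a$. At $z=\hbar=0$ it is the monodromy action.

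\begin{lem}\label{lem:loc}
The module $\gr\Hb$ is finitely generated and torsion-free over $\CC[\xi^{\pm1},z]$, and $\fa$ acts on it by zero. Moreover, $\Hb$ is finitely generated over $\Hr'$.
\end{lem}
\begin{proof}
Since $\Z^d$ acts freely with compact quotient, $H_*(\Fl_\gamma)$ is finitely generated over $\CC[\xi^{\pm1}]$. By the graded Nakayama lemma, $\gr\Hb$ is finitely generated over $\CC[\xi^{\pm1},z]$.

Yun's local main theorem \cite{Yun} says that $\CC[x^{\pm1}]^{S_N}$ acts on $H_c^*(\Fl_\gamma)$ through the canonical map to the group algebra of $\pi_0$ of the centralizer of $\gamma$. For $d=1$ this map is $x_i\mapsto\xi$. Also for $d=1$, each $\Fl_{\gamma,i}$ is projective, so homology is the graded dual of $H_c^*$. Thus $\fa$ kills $H_*(\Fl_\gamma)$ when $d=1$.

In general, $\Fl_\gamma^T$ is a disjoint union of copies of $\prod_a\Fl_{\gamma_a}$, where $\gamma_a=\zeta_a\varpi_a^m$. The copies are indexed by words $\mathsf w\in\{1,\dots,d\}^N$ containing each letter $n$ times; the letter $\mathsf w_i$ records the factor supporting $\mathcal L_i$. Localize $\CC[z,\hbar]$ at the prime $(\hbar)$, so that $\Fl_\gamma$ and $\Fl_\gamma^T$ have the same homology. On the summand $\mathsf w$, formulas \eqref{eq:action} say the following.
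\begin{itemize}
\item If $\mathsf w_i=\mathsf w_{i+1}$, then $s_i$ acts as a simple reflection of that factor.
\item If $\mathsf w_i\ne\mathsf w_{i+1}$, then $u_{i+1}-u_i$ is invertible, so modulo $\hbar$ the operator $s_i$ is the identity map to the summand $s_i\mathsf w$.
\item The operator $\pi$ rotates $\mathsf w$ and acts as $\pi$ on the factor $\mathsf w_1$.
\end{itemize}
Hence, modulo $\hbar$, the $x_i$ act as the operators $x_1,\dots,x_n$ of the $d$ factors. We obtain an embedding
\begin{equation}\label{eq:embed}
\gr\Hb\hookrightarrow H_*(\Fl_\gamma^T)\otimes\CC(z)=W\otimes_\CC\CC[\xi^{\pm1}]
\end{equation}
into a module killed by $\fa$. Here $W$ is the part in which every factor has length $0$. This proves the first sentence.

It follows that $\prod_i(\xi_a-x_i)=0$ on $\gr\Hb$. Also $\prod_i(z_a-u_i)=0$, because $\Lambda_0/t\Lambda_0$ and $\wt\Oc/t\wt\Oc$ have the same class in $T$-equivariant $K$-theory. So $\gr\Hb$ is finitely generated over $\CC[x^{\pm1},u]$, which gives the last claim.
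\end{proof}

\begin{prop}\label{prop:simple}
The bimodule $\Hb$ is simple.
\end{prop}
\begin{proof}
Let $\mathbb B\neq0$ be a sub-bimodule. The $[\nu]$ have distinct $u$-weights, so $\mathbb B\otimes\CC(z)$ is spanned by some of them. By \eqref{eq:action}, this set is closed under $\pi^{\pm1}$ and under every exchange of neighbors that stays in $\Fl_\gamma$. If $\bar\nu_i>\bar\nu_{i+1}$, the exchange stays in $\Fl_\gamma$ and lowers the number of inversions. So every fixed point is connected to an increasing one, and the increasing ones form a single $\pi$-orbit. Thus $\Hb/\mathbb B$ is $\CC[z]$-torsion. It vanishes by Lemmas \ref{lem:algebra} and \ref{lem:loc}.
\end{proof}

\begin{lem}\label{lem:rankH}
We have $\sum_jh^j\rk_{\CC[\xi^{\pm1}]}\gr_j\Hb=\Pi(h)$ and $\sum_iq^i\rk_{\CC[z]}H_*^T(\Fl^+_{\gamma,i})=\Pi(q)$.
\end{lem}
\begin{proof}
A positive fixed point consists of a word $\mathsf w$ and points $\varpi_a^{\lambda_a}\nu^{a}\in\Fl_{\gamma_a}$, with $\lambda_a\ge0$ and $\nu^a$ as in Theorem \ref{thm:MTW}. This gives the second formula.

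By finite generation, \eqref{eq:embed} maps $\gr_j\Hb$ into $W_j\otimes\CC[\xi^{\pm1}]$ for some $W_j\subset W$ of finite dimension over $\CC$. It maps $H^T_{2\delta-2j}(\Fl_\gamma^+)$ into $W_j\otimes\CC[\xi]$. So the latter group is a finitely generated graded $\CC[\xi]$-module, and its localization is $\gr_j\Hb$. The first series is therefore the limit, coefficient by coefficient in $h$, of
\[
\frac{(1-q)^d}{(1-h)^d}\sum_{\nu\in\Fl_\gamma^+}q^{|\nu|}h^{\delta-\dim C_\nu}\qquad\text{as }q\to1 .
\]
Terms in which some $|\lambda_a-\lambda_b|$ is at most a fixed constant do not affect the limit. Suppose $\lambda_a\gg\lambda_b$, and consider the pairs in \eqref{eq:dim} that involve both factors $a$ and $b$. In such a pair $\nu_i$ must belong to the factor $b$. For each of these $n$ indices $i$, all $m$ labels of the factor $a$ between $\bar\nu_i$ and $\bar\nu_i+M$ contribute. Hence $\dim C_\nu=\sum_a\dim C_{\nu^a}+\binom d2mn$ when the $\lambda_a$ are far apart. Since $\delta=d(m-1)(n-1)/2+\binom d2mn$, Theorem \ref{thm:MTW} completes the proof.
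\end{proof}

\subsection{Restriction to the regular locus}
The lattices that are cyclic over $R$ form an open subset of $\Sp_\gamma$. Its components are the $\wt\Oc^\times$-orbits $O_\lambda$ of the lattices $\varpi^\lambda R$, for $\lambda\in\Z^d$. Each $O_\lambda$ is smooth of dimension $\delta$ and has length $\delta+\sum\lambda_a$. The point $\varpi^\lambda R$ is fixed by the subtorus $\CC^*_\lambda\subset\wt T$ on which $z_a=-\lambda_a\hbar$. Let $\ell_\lambda\colon\Hb\to\CC$ be the value at $\hbar=1$ of
\[
H_*^{\wt T}(\Fl_\gamma)\xrightarrow{\pr_*}H_*^{\wt T}(\Sp_\gamma)\to H_*^{BM,\wt T}(O_\lambda)\cong H_{\wt T}^{2\delta-*}(O_\lambda)\to H^{2\delta-*}_{\CC_\lambda^*}(\{\varpi^\lambda R\})=\CC[\hbar].
\]
Put $\ell(v)=\sum_\lambda\ell_\lambda(v)\xi^\lambda$. The sum is finite, since a projective subvariety meets finitely many $O_\lambda$.

\begin{lem}\label{lem:periodH}
The map $\ell$ is a nonzero period, and $\ell(\Hb^+)\subset\CC[\xi]$. The subspace $\Hb^+$ is stable under $\CC[x,\xi]$ and under $E_0$.
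\end{lem}
\begin{proof}
By construction $\ell$ commutes with $\xi_a$ and $\ell_\lambda(z_av)=-\lambda_a\ell_\lambda(v)$, so $\ell$ is $\Dc'$-linear. By \eqref{eq:action}, $\pr_*$ is $S_N$-invariant. Over $O_\lambda$ the proper map $\pr$ is bijective. At $\varpi^\lambda R$ the line $\mathcal L_1$ is spanned by $\varpi^\lambda$, which has weight $0$ for $\CC^*_\lambda$. Hence $\ell\circ u_1=0$. As $ny_1=u_1x_1^{-1}$ and $y_i=s_{1i}y_1s_{1i}$, the map $\ell$ is a period. It takes the value $1$ on the class of the closure of $\pr^{-1}(O_0)\cap\Fl_\gamma$. Moreover, $O_\lambda$ meets $\Sp_\gamma^+$ only if all $\lambda_a\ge0$.

The operators $\pi$, $s_1,\dots,s_{N-1}$ and $\xi_a$ preserve $\Hb^+$, hence so does $\CC[x,\xi]$. Since $x_1\cdots x_N=\pi^N$, the operator $1+E_0$ sends $g(z)[\nu]$ to $g(z_1-n,\dots,z_d-n)[\nu]$. Now $\Hb/\Hb^+$ is $\CC[z]$-free, so $\Hb^+$ is the intersection of $\Hb$ with the $\CC(z)$-span of the positive fixed points. It is therefore stable under $E_0$.
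\end{proof}

\part{Coherent side}

\section{Character $D$-modules with marked eigenvalues}\label{sec:hodge}

\subsection{The Hodge module}
Let $V=\CC^M$, $G=\GL_M$ and $\fg=\mathfrak{gl}_M$. Let $B$ be the upper triangular Borel subgroup, with Lie algebra $\mathfrak b$. Let $\fr\subset\mathfrak b$ be the associative algebra of matrices with diagonal of the form $\xi^{(m)}$, and consider the projective morphism
\[
p\colon\wt\fX=G\times^B\fr\to\fX=\fg\times\CC^d,\qquad[g,X]\mapsto(gXg^{-1},\xi).
\]
Put $J=\{k:1\le k<M,\ m\nmid k\}$. The equation $\prod_{k\in J}X_{k,k+1}=0$ defines a normal crossing divisor $D\subset\wt\fX$. The multivalued function
\[
\varphi=\prod_{k\in J}X_{k,k+1}^{\,kn/m-\lceil kn/m\rceil}
\]
generates an $\mathrm{SL}_M$-equivariant rank one connection on $\wt\fX\setminus D$. Its monodromy is finite, and is nontrivial around each component of $D$. We let a scalar $\lambda\in G$ act by $\lambda^N$.

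Let $\Mc$ be the direct image under $p$ of the clean extension of this connection, with the Hodge filtration shifted to start in degree $0$. For $d=1$ it is the product of the cuspidal module $\mathbb N_{n,m}$ on $\mathfrak{sl}_m$ with the delta module of $\tr X=m\xi$. In general it is parabolically induced from the $d$-th external power of that module. Its direct image to $\fg$ is the module $\mathbb N_{N,M}\boxtimes\Oc_\CC$ of \cite[\S\S6.3, 7.1]{BHM}.

Write points of $T^*\fX$ as $(X,Y,\xi,\eta)$, where $Y_{kl}$ is the symbol of $\partial/\partial X_{lk}$. Let $\Zc$ be the locus where $[X,Y]=0$ and the joint spectrum of $(X,Y)$ consists of the points $(\xi_a,-\eta_a/m)$, each counted $m$ times. Let $\Zc_0$ be the closure of the part where these $d$ points are distinct. Put $U=\fg^{\mathrm{reg}}\times\CC^d$, and let $I\subset\CC[\fX]$ be the ideal generated by the functions $\tr X^k-mp_k(\xi)$.

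\begin{prop}\label{prop:support}
\begin{enumerate}
\item The complex $\Mc$ is a single module, and $\gr\Mc$ is a torsion-free Cohen--Macaulay sheaf on the reduced irreducible variety $\Zc_0$.
\item $F_j\Mc=\{\mu:I^{j+1}\mu=0\}$.
\item The locus where $X$ is not regular and $\xi_1\cdots\xi_d=0$ has codimension at least $2$ in $\Zc_0$.
\end{enumerate}
\end{prop}
\begin{proof}
The singular support of $\mathbb N_{n,m}$ consists of commuting nilpotent pairs \cite[Lemma 6.7]{BHM}. The estimates for singular support under smooth pullback and proper pushforward then give $SS(\Mc)\subset\Zc$.

Commuting nilpotent pairs in $\mathfrak{gl}_r$ form an irreducible variety of dimension $r^2-1$ \cite{Bar}. So the commuting pairs with a given joint spectrum, supported at $k$ points, form an irreducible variety of dimension $M^2-k$. The corresponding stratum of $\Zc$ has dimension $M^2+k$, and each hyperplane $\xi_a=0$ lowers this by one. For $k=d$ the stratum and its hyperplane sections are irreducible, and $X$ is regular at their generic points. This proves (3). It also shows that every nonzero holonomic module with singular support in $\Zc$ has singular support $\Zc_0$.

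A regular matrix has a unique stable flag for each ordering of its eigenvalues, and it is not scalar on any two-dimensional subquotient. Also, the adjoint quotient is smooth on $\fg^{\mathrm{reg}}$. So over $U$ the map $p$ is an embedding onto the smooth subvariety with ideal $I$, and $D$ is absent. Thus $\Mc|_U$ is the direct image of a line bundle with connection under this embedding. It follows that $\Mc$ lies in one degree, that it has multiplicity one along $\Zc_0$, and that (2) holds on $U$.

By \cite[Lemme 5.1.13]{Sa1}, $\gr\Mc$ is Cohen--Macaulay, which gives (1). In particular no nonzero section of $\gr\Mc$ vanishes over $U$, so (2) holds globally.
\end{proof}

Locally on $\wt\fX$, the Hodge filtration of the clean extension is generated by $\varphi$ \cite[\S3]{Sa2}. The annihilator of $\varphi$ is generated by first order operators whose symbols form a regular sequence and a basis of $\mathcal T=T\wt\fX(-\log D)$. The canonical bundles of $\wt\fX$ and $\fX$ are equivariantly trivial. So Saito's strictness theorem for projective direct images \cite[Th\'eor\`eme 5.3.1]{Sa1} gives
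\begin{equation}\label{eq:koszul}
\gr_j\Mc\cong Rp_*\bigl(\mathcal K\otimes\wedge^\bullet\mathcal T\otimes p^*\Sym^{j-\bullet}T\fX\bigr).
\end{equation}
Here $\mathcal K$ is the line bundle generated by $\varphi$, and the differential is the Koszul differential of $dp\colon\mathcal T\to p^*T\fX$. This is the analogue of the complexes in \cite{Ma} and \cite[\S7]{BHM}.

\subsection{The Calaque--Enriquez--Etingof bimodule}
Define $\Lb=\Lb_{M,N}=(\Gamma(\fX,\Mc)\otimes(V^*)^{\otimes N})^G$, with the induced filtration. We view its elements as multilinear maps $\phi\colon V^N\to\Gamma(\fX,\Mc)$. Write $Y$ also for the matrix of operators $\partial/\partial X_{lk}$. As in \cite{CEE} and \cite[\S7.6]{EGL}, the algebra $\Hr$ acts by permuting the arguments and by
\[
x_i\phi=\phi(\dots,Xv_i,\dots),\qquad y_i\phi=c\,\phi(\dots,Yv_i,\dots).
\]
This action commutes with $\Dc$.

For a matrix unit $e_{kl}$, let $\mathrm{ad}_{kl}$ be the vector field $[e_{kl},X]$. Invariance says that $\sum_i\phi(\dots,e_{kl}v_i,\dots)=(c^{-1}\delta_{kl}-\mathrm{ad}_{kl})\phi$. Multiply on the left by $(X^r)_{kl}$ or $(Y^r)_{kl}$ and sum over $k,l$. The terms with $\mathrm{ad}_{kl}$ cancel, and we find
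\begin{equation}\label{eq:traces}
p_r(x)=c^{-1}\tr X^r,\qquad p_r(y)=c^{r-1}\tr Y^r\qquad\text{on }\Lb .
\end{equation}
By Proposition \ref{prop:support}(2), it follows that
\begin{equation}\label{eq:order}
F_j\Lb=\{\phi:\fa^{j+1}\phi=0\}.
\end{equation}
For $d=1$ this is a form of Ma's identification \cite{Ma} of the Hodge filtration with the algebraic filtration of \cite{GORS}. By \eqref{eq:order}, $\Lb':=\Lb[\xi^{-1}]$ equals $\Lb[x^{-1}]$. It is a filtered bimodule containing $\Lb$, and it also satisfies \eqref{eq:order}.

The module $\gr\Lb$ is finitely generated over $\CC[\Zc_0]^G=\CC[\xi,\eta]$. By \eqref{eq:traces} and Proposition \ref{prop:support}(1),
\begin{equation}\label{eq:central}
p_r(x)=np_r(\xi),\qquad p_r(y)=np_r(-\eta/n)\qquad\text{on }\gr\Lb .
\end{equation}
Hence $\gr\Lb$ is finitely generated over $\CC[x,y]$, and \emph{$\Lb$ is finitely generated over $\Hr$.}

The projection $\fX\to\fg$ is finite on the support of $\Mc$, so the strictness theorem applies to it. It gives $\gr(\mathbb N_{N,M}\boxtimes\Oc_\CC)=\gr\Mc/(\eta)$. By \cite[Theorem 6.9 and \S8.1]{BHM}, we obtain
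\begin{equation}\label{eq:quotient}
\Lr\cong\Lb\Big/\sum_a\partial_a\Lb\quad\text{as filtered $\Hr$-modules},\qquad\gr\Lr\cong\gr\Lb/(\eta).
\end{equation}
Finally, $\Mc$ is the minimal extension of the $S_d$-equivariant connection of \cite[\S6.3]{BHM}. So $S_d$ acts on $\Lb$, commuting with $\Hr$ and permuting the $\xi_a$ and the $\partial_a$. We twist this action by the sign, so that \eqref{eq:quotient} is equivariant.

\begin{lem}\label{lem:rankL}
We have $\sum_jh^j\rk_{\CC[\xi]}\gr_j\Lb=\Pi(h)$.
\end{lem}
\begin{proof}
Let $w_k$ be the weight of the $k$-th coordinate function on $V$. Then $X_{kl}$ has weight $w_k/w_l$, and $\varphi$ has weight $w^{-b}$, where $b_k=\lceil kn/m\rceil-\lceil(k-1)n/m\rceil$. Grade \eqref{eq:koszul} by giving linear coordinates degree $q$ and constant vector fields degree $h$. Linear vector fields then have degree $qh$.

Over $\fr$, the bundle $\mathcal T$ is built from $\fg/\mathfrak b$, the fields $X_{k,k+1}\partial/\partial X_{k,k+1}$ for $k\in J$, and the remaining constant fields on $\fr$. So $p^*T\fX-\mathcal T$ has character
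\[
Mh-(M-d)qh+(h-qh)\sum_{k<l}\frac{w_k}{w_l}+h\sum_{k\in J}\frac{w_{k+1}}{w_k}.
\]
By \eqref{eq:koszul} and the Weyl character formula, the Hilbert series of $\gr\Lb$ in this grading is the coefficient of $w^b$ in
\[
\frac{(w_1+\dots+w_M)^N(1-qh)^{M-d}}{(1-q)^d(1-h)^M\prod_{k\in J}(1-hw_{k+1}/w_k)}\ \prod_{k<l}\frac{(1-w_k/w_l)(1-qhw_k/w_l)}{(1-qw_k/w_l)(1-hw_k/w_l)},
\]
expanded in $q$ and $h$. Multiply by $(1-q)^d$. For each power of $h$ only finitely many monomials then contribute, so we may set $q=1$, and the last product becomes $1$. (A similar specialization is used in \cite{GN}.) The series of ranks is therefore
\[
(1-h)^{-d}\,[w^b]\ (w_1+\dots+w_M)^N\prod_{k\in J}(1-hw_{k+1}/w_k)^{-1}.
\]
For a word in $\{1,\dots,M\}^N$, let $a_k$ be the number of its letters that are at most $k$, minus $\lceil kn/m\rceil$. The word contributes exactly when $a_k\ge0$ for all $k$ and $a_k=0$ for $m\mid k$, and it then contributes $h^{\sum a_k}$. Such a word is one of the $N!/n!^d$ shuffles of $d$ parking functions written in consecutive alphabets. For a single parking function, $\sum a_k=(m-1)(n-1)/2-\sum\mathsf p_i$.
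\end{proof}

\subsection{Integration over companion matrices}
Let $S=\{X:X_{kl}=\delta_{k,l+1}\text{ for }k\ge2\}$, and let $v_\circ$ be the first basis vector of $V$. For $X\in S$ we have $\det(v_\circ,Xv_\circ,\dots,X^{M-1}v_\circ)=1$. The traces $\tr X^k$ with $1\le k\le M$ are coordinates on $S$.

The subvariety $S\times\CC^d$ meets the support of $\Mc$ transversally, in the graph of a map $\CC^d\to S$. A connection on $\CC^d$ with finite monodromy and regular singularities is trivial. So the restriction $\Mc_S$ is the delta module of this graph. Integration along $S$ is a $\Dc$-linear map
\[
\textstyle\int\colon\Mc_S\to\Mc_S\big/\sum_l(\partial/\partial X_{1l})\Mc_S\cong\CC[\xi].
\]
It is bijective on $F_0\Mc_S$, and $\int f\mu=0$ for all $f\in\CC[S]$ only if $\mu=0$. Define
\[
\textstyle\ell(\phi)=\int\phi(v_\circ,\dots,v_\circ)|_S ,
\]
and extend $\ell$ to $\Lb'$ by localization.

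\begin{lem}\label{lem:periodL}
The map $\ell$ is a period, and $\Phi\colon\Lb'\to\mathbb E$ is injective.
\end{lem}
\begin{proof}
Invariance under $S_N$ is clear. Since $Yv_\circ$ involves only the derivatives $\partial/\partial X_{1l}$, we have $\ell(y_i\phi)=0$. Suppose $\Phi(\phi)=0$. By \eqref{eq:traces}, the section $\phi(X^{k_1}v_\circ,\dots,X^{k_N}v_\circ)|_S$ integrates to zero against all of $\CC[S]$, so it vanishes. Hence $\phi|_S=0$. By equivariance $\phi|_U=0$, so $\phi=0$.
\end{proof}

\subsection{The substitution $Y\mapsto XY$}
On $\gr\Hb$ the Chern class $u_i$ is $nx_iy_i$, whereas in Theorem \ref{thm:A} it is $ny_i$. The following map accounts for the difference. We regard each $E_k$ as a map $\gr_j\Lb'\to\gr_{j-1}\Lb'$.

\begin{prop}\label{prop:theta}
There is a $\CC[x,\xi]$-linear, $S_N\times S_d$-equivariant graded automorphism $\theta$ of $\gr\Lb'$ with the following properties.
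\begin{enumerate}
\item It is the identity on $\gr_0$, and $\theta y_i=x_iy_i\theta$ and $\theta\eta_a=\xi_a\eta_a\theta$.
\item $E_k\theta=\theta E_{k+1}$ for all $k\ge0$.
\item Let $v\in\gr_j\Lb'$. If $\ell(fE_{k_1}\cdots E_{k_j}v)\in\CC[\xi]$ for all $f\in\CC[x]$ and all $k_1,\dots,k_j\ge0$, then $v\in\theta(\gr_j\Lb)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The tangent space of $\wt\fX$ at $[1,X]$ is the quotient of $\fg\oplus\fr$ by the pairs $(\alpha,-[\alpha,X])$ with $\alpha\in\mathfrak b$. In these terms $dp(\alpha,\beta)=([\alpha,X]+\beta,\xi(\beta))$. Right multiplication $(\alpha,\beta)\mapsto(\alpha X,\beta X)$ defines a $G$-equivariant endomorphism of $T\wt\fX$. The map $dp$ intertwines it with the endomorphism $(\dot X,\dot\xi_a)\mapsto(\dot XX,\dot\xi_a\xi_a)$ of $T\fX$. It preserves $\mathcal T$, because
\[
(\beta X)_{k,k+1}=\beta_{kk}X_{k,k+1}+\beta_{k,k+1}X_{k+1,k+1}.
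\]
Where $\xi_1\cdots\xi_d\neq0$, right multiplication by $X^{-1}$ also preserves $\mathcal T$ and gives an inverse.

By \eqref{eq:koszul} we obtain a $G$-equivariant $\CC[\fX]$-linear automorphism $\theta$ of $\gr\Mc[\xi^{-1}]$. It is the identity on $\gr_0$ and is semilinear for $(Y,\eta_a)\mapsto(XY,\xi_a\eta_a)$. Over $U$ the sheaf $\gr\Mc$ is generated by $\gr_0$, so these two properties determine $\theta$. In particular $\theta$ commutes with $S_d$. Passing to invariants gives (1).

(2) Over $U$, the sheaf $\gr_j\Mc$ is $\gr_0\Mc$ tensored with the $j$-th symmetric power of the normal bundle of the support. A function $g\in I$ maps $\gr_j$ to $\gr_{j-1}$ by contraction with $-dg$. Put
\[
\omega_k=\tr(X^{k-1}dX)-m\sum_a\xi_a^{k-1}d\xi_a .
\]
By \eqref{eq:traces}, $E_k$ is contraction with $-c^{-1}\omega_k$ for $k\ge1$. This also holds for $k=0$. Indeed, \eqref{eq:traces} implies $(x_1\cdots x_N)^m=(\det X)^n$. Since $E_0$ is locally nilpotent, it acts as the binomial series $g^{n/m}-1$, where $g=\det X/\prod\xi_a^m$. Now right multiplication by $X$ pulls $\omega_k$ back to $\omega_{k+1}$, which gives (2).

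(3) Write $v=\theta v'$. By (1) and (2),
\[
\phi:=E_{k_1}\cdots E_{k_j}v=E_{k_1+1}\cdots E_{k_j+1}v'\in F_0\Lb' .
\]
The hypothesis says that all the sections $\phi(X^{r_1}v_\circ,\dots,X^{r_N}v_\circ)|_S$ lie in $F_0\Mc_S$. So $\phi$ has no poles on $S\times\CC^d$. By equivariance it has none on $U$, since $G\times S\to\fg^{\mathrm{reg}}$ is smooth and surjective. The forms $\omega_1,\dots,\omega_M$ are a basis of the conormal bundle over $U$, so $v'$ has no poles over $U$ either. Thus $v'$ is a section of $\gr\Mc\otimes(V^*)^{\otimes N}$ away from the locus in Proposition \ref{prop:support}(3). This sheaf is Cohen--Macaulay, so $v'$ extends to all of $\Zc_0$.
\end{proof}

\part{Comparison}

\section{Comparison of the two modules}\label{sec:comparison}

\begin{thm}\label{thm:quantum}
There is an isomorphism of filtered bimodules $\Hb\cong\Lb'$ that matches the two periods. It induces an isomorphism of filtered $\Hr'$-modules $H_*^{\CC^*}(\Fl_\gamma)|_{\hbar=1}\cong\Lr[x^{-1}]$.
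\end{thm}
\begin{proof}
By Proposition \ref{prop:simple} and Lemmas \ref{lem:periodH} and \ref{lem:periodL}, the periods embed both $\Hb$ and $\Lb'$ in $\mathbb E$. By Lemma \ref{lem:loc}, $\fa^{j+1}F_j\Hb=0$. So $\Hb\cap\Lb'\neq0$ by Lemma \ref{lem:algebra}(2), and $\Hb\subset\Lb'$ by simplicity. By \eqref{eq:order}, $F_j\Hb\subset F_j\Lb'$.

By Lemmas \ref{lem:rankH} and \ref{lem:rankL}, the modules $F_j\Hb$ and $F_j\Lb'$ have the same finite rank over $\CC[\xi^{\pm1}]$. Hence $\Lb'/\Hb$ is $\CC[\xi]$-torsion, and it vanishes by Lemma \ref{lem:algebra}(1). Now $F_j\Lb'/F_j\Hb$ is a torsion submodule of $\Hb/F_j\Hb$, which is torsion-free by Lemma \ref{lem:loc}. So the filtrations agree.

For the last claim, multiplication by $\xi_1\cdots\xi_d$ carries $\sum\partial_a\Lb'$ onto $\sum z_a\Lb'$. Now use \eqref{eq:quotient}.
\end{proof}

From now on we identify $\Hb$ with $\Lb'$. In particular $\Eu$ is diagonalizable on $\Lb$, with integer eigenvalues. Let $\gr_{i,j}\Lb\subset\gr_j\Lb$ be the eigenspace for the eigenvalue $i-j$. Then $\xi_a$ has bidegree $(1,0)$ and $\eta_a$ has bidegree $(0,1)$. On the quotient \eqref{eq:quotient} we have $\Eu=\eu-d/2$, so this induces the bigrading of the introduction.

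\begin{lem}\label{lem:sl2}
We have $\dim\gr_{i,j}\Lb=\dim\gr_{j,i}\Lb$. Consequently $\sum_iq^i\rk_{\CC[\eta]}\gr_{i,*}\Lb=\Pi(q)$.
\end{lem}
\begin{proof}
The operators $E_2$, $\Eu$ and $E_2^*=-\frac12\bigl(p_2(y)-\frac1np_2(\partial)\bigr)$ form an $\mathfrak{sl}_2$-triple. By \eqref{eq:central}, $E_2F_j\subset F_{j-1}$ and $E_2^*F_j\subset F_{j+1}$. So the triple acts on $\gr\Lb$, with $E_2$ and $E_2^*$ of bidegrees $(1,-1)$ and $(-1,1)$. It preserves the subspaces of fixed $i+j$, which are finite-dimensional because $\gr\Lb$ is finitely generated over $\CC[\xi,\eta]$. This gives the symmetry. The rank of a finitely generated graded module is determined by its Hilbert series, so the second claim follows from Lemma \ref{lem:rankL}.
\end{proof}

\begin{thm}\label{thm:positive}
The map $\theta$ restricts to isomorphisms $\gr_{i,j}\Lb\cong H^T_{2\delta-2j}(\Fl^+_{\gamma,i})$. They commute with $S_N\times S_d$, $x_k$ and $\xi_a$, and they carry $ny_k$ to $u_k$ and $-\eta_a$ to $z_a$. Modulo $\eta$ they give the isomorphism of Theorem \ref{thm:A}.
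\end{thm}
\begin{proof}
A class in $H^T_{2\delta-2j}(\Fl_\gamma^+)$ lifts to an element $v\in F_j\Hb\cap\Hb^+$. By Lemma \ref{lem:periodH}, every $fE_{k_1}\cdots E_{k_j}v$ with $f\in\CC[x]$ and $k_1,\dots,k_j\ge0$ lies in $\Hb^+$, so its period is a polynomial. By Proposition \ref{prop:theta}(3), $H_*^T(\Fl_\gamma^+)\subset\theta(\gr\Lb)$.

The products $E_{k_1}\cdots E_{k_j}$ are jointly injective on $\gr_j\Lb'$, by \eqref{eq:order}. So Proposition \ref{prop:theta}(2) shows that $\theta$ raises $\Eu$ by $j$ on $\gr_j$. As $\Eu$ is the length, we get inclusions of $\CC[z]$-modules
\[
H_*^T(\Fl^+_{\gamma,i})\subset\theta(\gr_{i,*}\Lb)\subset H_*^T(\Fl_{\gamma,i}).
\]
The first two have the same finite rank, by Lemmas \ref{lem:rankH} and \ref{lem:sl2}. The quotient of the third by the first is free. So the first inclusion is an equality. The statements about $S_N$, $x$, $\xi$, $y$ and $\eta$ follow from Proposition \ref{prop:theta}. Reducing modulo $\eta$ and using \eqref{eq:quotient} gives $\gr_{i,j}\Lr\cong H_{2\delta-2j}(\Fl^+_{\gamma,i})$.

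It remains to compare the two actions of $S_d$ on $\Hb=\Lb'$. This bimodule is simple and of countable dimension, so its endomorphisms are scalars. Hence the two actions differ by a character. Since $\gr_{i,j}\Lr\ne0$ forces $i\ge0$ and $j\le\delta$, the lowest $\eu$-eigenspace of $\Lr$ is $\gr_{0,\delta}\Lr=H_0(\Fl^+_{\gamma,0})$. The variety $\Fl^+_{\gamma,0}$ is a classical Springer fiber. So this space is a line, on which $S_N$ and the monodromy act trivially. It must therefore be the lowest weight space of $V_{(d)}\otimes\Lr_c((N))$, and the algebraic action on it is trivial too. The character is thus trivial.
\end{proof}

The last paragraph also shows that the isomorphisms of Theorem \ref{thm:quantum} are $S_d$-equivariant.

\section{Coherent sheaves on Hilbert schemes}\label{sec:hilb}

The sheaf $\mathcal F_{M,N}$ is built from $N\times N$ matrices, while $\Lb_{M,N}$ is built from $M\times M$ matrices. We pass between them by realizing $S_N$-invariants as functions.

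\subsection{Symbols}
For a polynomial $\psi(w)=\sum\psi_kw^k$ and $v\in\gr_j\Lb$, put
\[
\wt\sigma(v)=\frac{(-1)^j}{j!}\Bigl(\sum_k\psi_kE_{k+1}\Bigr)^jv\in F_0\Lb,\qquad\sigma(v)=\ell(\wt\sigma(v)).
\]
We regard $\sigma(v)$ as a function of $(\xi,\psi)$. By the proof of Proposition \ref{prop:theta}(2), $\wt\sigma$ is evaluation at the conormal vector $Y=c^{-1}\psi(X)$, $\eta_a=-n\psi(\xi_a)$. In particular $\wt\sigma(y_iv)=\psi(x_i)\wt\sigma(v)$.

By Springer theory, $\pr_*$ identifies the $S_N$-invariants in the homology of $\Fl_\gamma$, or of $\Fl_\gamma^+$, with the homology of $\Sp_\gamma$, or of $\Sp_\gamma^+$. Let $\phi_0\in(F_0\Lb)^{S_N}$ correspond to the closure of $O_0$, so that $\ell(\phi_0)=1$. For $\phi\in(F_0\Lb)^{S_N}$, symmetrizing $f$ shows that $\ell(\phi)$ determines every $\ell(f\phi)$. Hence $\phi=\ell(\phi)\phi_0$. By \eqref{eq:order} and polarization, $\sigma$ is therefore injective on $(\gr\Lb_{M,N})^{S_N}$. Let $\Sigma_{M,N}$ be its image. It is graded by the degree in $\psi$, so it is unchanged by rescaling $\psi$.

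The next lemma is a bimodule form of the symmetry in $m$ and $n$ found in \cite{CEE,EGL}.

\begin{lem}\label{lem:symmetry}
$\Sigma_{M,N}=\Sigma_{N,M}$.
\end{lem}
\begin{proof}
Since $\Lb'$ is simple, every proper quotient of $\Lb$ is $\CC[\xi]$-torsion. By Lemma \ref{lem:algebra}(1), $\Lb$ is simple. So $\Lb^{S_N}$ is generated by $\phi_0$ under $\Dc$ and the spherical subalgebra of $\Hr$. This subalgebra is generated by the $p_k(x)$ and $p_2(y)$: their iterated commutators have symbols proportional to $\sum_ix_i^ay_i^b$, and these generate $\CC[x,y]^{S_N}$.

Put $P_k=p_k(x)/n$, so that $P_0=d$. The map $\Phi$ embeds $\Lb^{S_N}$ in $\Hom_\CC(\CC[P_1,P_2,\dots],\CC[\xi])$ and sends $\phi_0$ to the homomorphism $P_k\mapsto p_k(\xi)$. The element $np_2(y)$ acts by precomposition with $n$ times the Dunkl Laplacian. By the chain rule, this operator is
\[
\sum_{k,l\ge1}kl\,P_{k+l-2}\frac{\partial^2}{\partial P_k\partial P_l}+\sum_{k\ge2}k\Bigl((m+n)(k-1)P_{k-2}-mn\sum_{a+b=k-2}P_aP_b\Bigr)\frac{\partial}{\partial P_k},
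\]
which is symmetric in $m$ and $n$. Hence $\Lb_{M,N}^{S_N}$ and $\Lb_{N,M}^{S_M}$ have the same image. On it, the two operators $E_k$ are $n/k$ and $m/k$ times $P_k-p_k(\xi)$. So the filtrations agree, by \eqref{eq:order}, and the symbols agree after rescaling $\psi$.
\end{proof}

\subsection{The shift map}
Replacing $\gamma$ by $t\gamma$ replaces $m$ by $m+n$ and $\delta$ by $\delta+\binom N2$. Let $\pr^*$ be the smooth pullback to the flag bundle $\pr^{-1}(\Sp_\gamma)$, followed by pushforward to $\Fl_{t\gamma}$. Then $\mathsf S=\pr^*\pr_*\colon\Hb_\gamma^{S_N}\to\Hb_{t\gamma}$ commutes with $\Dc'$ and preserves the filtration, the length and the positive part. The following is the usual shift isomorphism (compare \cite{GKO}).

\begin{lem}\label{lem:shift}
The map $\mathsf S$ is injective, lands in the sign-isotypic part, and commutes with $\CC[x]^{S_N}$.
\end{lem}
\begin{proof}
Let $\be$ and $\be_-$ be the trivial and sign idempotents. Let $\nu$ be a fixed point over the lattice $\Lambda$, and let $\nu'$ run over the reorderings of $(\nu_1,\dots,\nu_N)$. By localization, $\pr^*[\Lambda]=\sum_{\nu'}[\nu']/\prod_{i<j}(\nu'_i-\nu'_j)$. Using \eqref{eq:action}, one checks on simple reflections that this vector is anti-invariant, and that
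\[
\be[\nu]=\frac1{N!}\sum_{\nu'}\prod_{i<j}\frac{\nu'_j-\nu'_i+m}{\nu'_j-\nu'_i}[\nu']\ \text{ in }\Hb_\gamma,\qquad
\be_-[\nu]=\frac1{N!}\prod_{i<j}(\nu_i-\nu_j+m+n)\,\pr^*[\Lambda]\ \text{ in }\Hb_{t\gamma}.
\]
The normalizations come from the identity $\sum_{\nu'}\prod_{i<j}\bigl(1+\frac{s}{\nu'_i-\nu'_j}\bigr)=N!$, valid for all $s$. The last product in the display vanishes if $\Lambda\notin\Sp_\gamma$.

The elementary symmetric polynomial $e_r(x)$ acts by $\binom Nr\be\pi^r$ on invariants and by $(-1)^{r(N-r)}\binom Nr\be_-\pi^r$ on anti-invariants. Substitute the formulas above and apply the same identity to the first $r$ and the last $N-r$ entries. In both bases, $\{\be[\nu]\}$ and $\{\pr^*[\Lambda]\}$, the result is
\[
[\Lambda]\mapsto\sum_{|Q|=r}\ \prod_{i\in Q,\,j\notin Q}\frac{\nu_j-\nu_i+m}{\nu_j-\nu_i}\,[\Lambda_Q],
\]
where $Q\subset\{1,\dots,N\}$ and $\Lambda_Q$ is obtained by adding $n$ to $\nu_i$ for $i\in Q$.
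\end{proof}

\subsection{Identification of the sheaf}
Let $\Mc^\flat$ be the Hodge module on $\mathfrak{gl}_N\times\CC^d$ obtained by exchanging $M$ and $N$ in \S\ref{sec:hodge}, and put
\[
\mathsf N_k=\bigl(\gr\Mc^\flat\otimes{\det}^k\otimes\CC[\CC^N]\bigr)^{\GL_N}.
\]
The ring of semi-invariant functions on the reduced variety of triples $(X,Y,v)$ with $[X,Y]=0$ acts on $\bigoplus\mathsf N_k$. This ring is generated by traces and by determinants of vectors $X^aY^bv$. Restriction to diagonal $X,Y$ and $v=(1,\dots,1)$ identifies it with $\bigoplus A^k$.

\begin{thm}\label{thm:sheaf}
There are $A^0$-linear isomorphisms $H_*^T(\Sp^+_{t^k\gamma})\cong\mathsf N_k$, for $k\ge0$, which carry $z_a$ to $-\eta_a$ and the maps \eqref{eq:star} to the action of $A$. Consequently $\bigoplus_kH_*(\Sp^+_{t^k\gamma})$ is a graded $\bigoplus A^k$-module with associated sheaf $\mathcal F_{M,N}\boxtimes\Oc_{\CC\times0}$.
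\end{thm}
\begin{proof}
Let $\Delta=\prod_{i<j}(x_j-x_i)$. For $a\in A^k$, let $\hat a(\xi,\psi)$ be the value at $x=\xi^{(n)}$ of the symmetric polynomial $a(x,\psi(x))/\Delta^k$. We identify both sides with $\bigoplus_k\Sigma_{M+kN,N}$ in such a way that $a$ acts by $\hat a$, and $z_a$ or $-\eta_a$ acts by $n\psi(\xi_a)$.

\emph{The coherent side.} Replacing $M$ by $M+kN$ only twists $\Mc^\flat$ by $\det^k$. Hence $\mathsf N_k=(\gr\Lb_{N,M+kN})^{S_{M+kN}}$. Evaluate its elements at $X\in S$, $v=v_\circ$ and $Y=\psi(X)$. Up to rescaling $\psi$ this is $\sigma$, so by Lemma \ref{lem:symmetry} it identifies $\mathsf N_k$ with $\Sigma_{M+kN,N}$. At this point $\eta_a=-n\psi(\xi_a)$. The semi-invariant $\Delta=\det(v,Xv,\dots,X^{N-1}v)$ equals $1$ there, so $a$ takes the value $\hat a$.

\emph{The constructible side.} By Theorem \ref{thm:positive}, $\sigma\theta^{-1}$ identifies $H_*^T(\Sp_\gamma^+)$ with $\Sigma_{M,N}$, and it has the required behavior on $A^0$ and $z_a$. By Proposition \ref{prop:theta}(2), the map $\wt\sigma\theta^{-1}$ equals $\frac{(-1)^j}{j!}(\sum\psi_kE_k)^j$ in degree $j$. By Lemma \ref{lem:shift}, it commutes with $\mathsf S$. Hence, for $a\in A$,
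\[
\sigma\theta^{-1}(a\cdot\mathsf Sv)=\ell\bigl(a(x,\psi(x))\,\mathsf S\phi_0\bigr)\,\sigma\theta^{-1}(v)=\kappa\,\hat a\,\sigma\theta^{-1}(v),\qquad\kappa=\ell(\Delta\,\mathsf S\phi_0).
\]
The class $\Delta\,\mathsf S\phi_0$ is positive and has length $\delta+\binom N2$, which is the length of $O_0$ for $t\gamma$. So $\kappa$ is a constant. If $\kappa=0$, then antisymmetrizing $f$ gives $\ell(f\mathsf S\phi_0)=0$ for all $f$. This contradicts the injectivity of $\Phi$ and $\mathsf S$, so $\kappa\ne0$. Apply this to each $t^k\gamma$, and rescale the identifications successively to make every $\kappa$ equal to $1$. This proves the first statement.

Reducing modulo $z$ gives
\[
\bigoplus_kH_*(\Sp^+_{t^k\gamma})\cong\bigoplus_k\bigl(\gr(\mathbb N_{M,N}\boxtimes\Oc_\CC)\otimes{\det}^k\otimes\CC[\CC^N]\bigr)^{\GL_N}.
\]
The sheaf attached to the right side is obtained by restricting to the locus where $v$ is cyclic and descending along the free $\GL_N$-action. By \cite[Definition 8.4]{BHM}, it is $\mathcal F_{M,N}\boxtimes\Oc_{\CC\times0}$.
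\end{proof}

\begin{thebibliography}{GORS}
\bibitem[Bar]{Bar} V. Baranovsky, \emph{The variety of pairs of commuting nilpotent matrices is irreducible}, Transform. Groups 6 (2001).
\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. 3 (1996).
\bibitem[BHM]{BHM} P. Boixeda Alvarez, T. Hameister, X. Ma, \emph{Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case}, arXiv:2611.14190.
\bibitem[BL]{BL} P. Boixeda Alvarez, I. Losev, \emph{Affine Springer fibers, Procesi bundles, and Cherednik algebras}, arXiv:2104.09543.
\bibitem[CEE]{CEE} D. Calaque, B. Enriquez, P. Etingof, \emph{Universal KZB equations: the elliptic case}, Progr. Math. 269 (2009).
\bibitem[CO]{CO} E. Carlsson, A. Oblomkov, \emph{Affine Schubert calculus and double coinvariants}, arXiv:1801.09033.
\bibitem[EGL]{EGL} P. Etingof, E. Gorsky, I. Losev, \emph{Representations of rational Cherednik algebras with minimal support and torus knots}, Adv. Math. 277 (2015).
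\bibitem[Gin]{Gin} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
\bibitem[GKO]{GKO} E. Gorsky, O. Kivinen, A. Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, arXiv:2204.00303.
\bibitem[GMV]{GMV} E. Gorsky, M. Mazin, M. Vazirani, \emph{Affine permutations and rational slope parking functions}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[GN]{GN} E. Gorsky, A. Negu\c t, \emph{Refined knot invariants and Hilbert schemes}, J. Math. Pures Appl. 104 (2015).
\bibitem[GORS]{GORS} E. Gorsky, A. Oblomkov, J. Rasmussen, V. Shende, \emph{Torus knots and the rational DAHA}, Duke Math. J. 163 (2014).
\bibitem[Hai]{Hai} M. Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. 193 (1998).
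\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).
\bibitem[KO]{KO} D. Kim, J. Oh, \emph{The elliptic Hall algebra and the combinatorics of affine Springer fibers}, arXiv:2611.14177.
\bibitem[Ma]{Ma} X. Ma, \emph{From Cherednik algebras to knot homology via cuspidal $D$-modules}, preprint (2024).
\bibitem[MTW]{MTW} J. McCammond, H. Thomas, N. Williams, \emph{Fixed points of parking functions}, arXiv:1901.02906.
\bibitem[Mel]{Mel} A. Mellit, \emph{Toric braids and $(m,n)$-parking functions}, Duke Math. J. 170 (2021).
\bibitem[OY1]{OY1} A. Oblomkov, Z. Yun, \emph{Geometric representations of graded and rational Cherednik algebras}, Adv. Math. 292 (2016).
\bibitem[OY2]{OY2} A. Oblomkov, Z. Yun, \emph{The cohomology ring of certain compactified Jacobians}, arXiv:1710.05391.
\bibitem[Sa1]{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
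\bibitem[Sa2]{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Suz]{Suz} T. Suzuki, \emph{Rational and trigonometric degeneration of the double affine Hecke algebra of type $A$}, Int. Math. Res. Not. (2005).
\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \emph{Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case}, Duke Math. J. 147 (2009).
\bibitem[Yun]{Yun} Z. Yun, \emph{The spherical part of the local and global Springer actions}, Math. Ann. 359 (2014); arXiv:1106.2259.
\end{thebibliography}
\end{document}
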